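\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\kk}{\Bbbk}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
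\newcommand{\cV}{\mathcal{V}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\H}{\mathrm{H}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\corank}{corank}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\begin{document}

\title[$p$-converse theorems at all primes]{$p$-converse theorems for abelian varieties\\ with real multiplication at all primes}
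\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of weight $2$ with trivial character and let $\fp$ be any prime of its Hecke field. We prove that if the $\fp$-Selmer rank of $f$ is $0$ or $1$, then it equals the analytic rank. There is no hypothesis on the reduction type, on the residual representation, or on the residue characteristic, which may be $2$. This gives the $p$-converse to the theorem of Gross--Zagier and Kolyvagin for all abelian varieties over $\Q$ with real multiplication. We follow the tame deformation strategy announced by OpenAI for elliptic curves. The key step is a congruence with cusp forms on $\mathrm U(3,1)$, which we obtain from a measure with values in theta series of one fixed weight.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Statement of the main results}
Let $f=\sum a_j\bq^j\in S_2(\Gamma_0(N))$ be a newform. Let $\Q_f$ be its Hecke field, which is totally real, and $A_f/\Q$ the associated abelian variety. For a prime $\fp\mid p$ of $\Q_f$, let $V_\fp(f)$ be the rational $\fp$-adic Tate module of $A_f$. The dimension of the Bloch--Kato group $\H^1_f(\Q,V_\fp(f))$ is the corank of the $\fp^\infty$-Selmer group of $A_f$. By Gross--Zagier and Kolyvagin--Logachev \cite{GZ,KL}, for $r\in\{0,1\}$,
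\begin{equation}\label{GZK}
\ord_{s=1}L(f,s)=r\ \Rightarrow\ \rk_\Z A_f(\Q)=r\dim A_f\ \text{ and }\ \#\Sha(A_f/\Q)<\infty .
\end{equation}
In that case $\H^1_f(\Q,V_\fp(f))$ has dimension $r$ for every $\fp$.

A $p$-converse theorem recovers the analytic rank from this dimension at a single prime. Keller and Yin \cite{KY} proved one when $A_f$ is an elliptic curve and $p$ is an odd Eisenstein prime of potentially good ordinary reduction. Recently OpenAI \cite{OA1,OA2} announced it for all elliptic curves over $\Q$ and all primes. We prove it for all $f$ and all $\fp$.

\begin{maintheorem}\label{thmA}
Let $f\in S_2(\Gamma_0(N))$ be a newform, let $\fp$ be any prime of $\Q_f$, and let $r\in\{0,1\}$. Then
\[
\dim\H^1_f(\Q,V_\fp(f))=r\ \Rightarrow\ \ord_{s=1}L(f,s)=r .
\]
\end{maintheorem}

We say that $A/\Q$ has \emph{real multiplication} if $\End_\Q(A)\otimes\Q$ contains a totally real field of degree $\dim A$.

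\begin{maintheorem}\label{thmB}
Let $A/\Q$ be an abelian variety with real multiplication and let $p$ be any prime. If $\corank_{\Z_p}\Sel_{p^\infty}(A/\Q)<2\dim A$, then
\[
\ord_{s=1}L(A,s)=\rk_\Z A(\Q)=\corank_{\Z_p}\Sel_{p^\infty}(A/\Q)
\]
and $\#\Sha(A/\Q)<\infty$.
\end{maintheorem}

\subsection{Method of proof and outline of the paper}
We pass to an imaginary quadratic field $K$ over which the Selmer rank is $1$, and assume that the Heegner point is torsion. The contradiction comes in four steps, in which $b$ is $1$ or $3$.
\begin{enumerate}[I.]
\item We deform a Greenberg Selmer group along a ring class character with a parameter $t$, ramified only at auxiliary primes. Modulo $t^b$ this group has dimension less than $b$.
\item A toric period of $f$ is divisible by $t^b$.
\item Over a real quadratic field, this period divides the constant terms of a non-zero theta lift of $f$ to $\mathrm U(3,1)$.
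\item The lift is therefore congruent to cusp forms. Their Galois representations show that the Selmer group in I has dimension at least $b$.
\end{enumerate}
Section~\ref{sec:fields} contains the choice of fields and a parity theorem. Steps I--IV occupy Sections~\ref{sec:tame}--\ref{sec:cong}, and the main theorems are deduced in Section~\ref{sec:proof}.

\subsection{Relation to previous works}
The first $p$-converse theorems without complex multiplication came from Iwasawa theory at good ordinary primes, under hypotheses on the residual representation \cite{SU,Sk,Zh}. Eisenstein primes were treated in \cite{CGLS,KY}. Congruences on $\mathrm U(3,1)$ were introduced into this subject by Wan \cite{Wan}.

The plan I--IV is that of \cite{OA1}, which we know through the notes of Burungale and Tian \cite[\S1.2]{BT}. The tame deformation, the third-order vanishing in step II, the real quadratic base change, the choice of theta lift, and the use of two unary theta series to detect it all come from there. Sections~\ref{sec:tame} and~\ref{sec:periods} adapt those arguments to general coefficients. No result of \cite{OA1,OA2} is used.

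Our step III is different. In \cite{OA1} the theta lift varies with the weight. The required uniformity rests on estimates for differential operators that need $p$ odd, and \cite[Remark~1.3]{BT} leaves open whether this restriction is essential. The prime $2$ is treated in \cite{OA2} by another method; see also \cite{BT2}. We keep the Gaussian at infinity and vary only the Schwartz function at $p$ and at the auxiliary primes. Boundedness then follows from the $\bq$-expansion principle for Siegel modular forms, at every prime. We identify the constant terms with toric periods directly, through the Shimizu lift; compare \cite{Ha}. The only non-vanishing of Hecke $L$-values we need is at the edge of the critical strip.

One input is taken from a preprint without proof, namely the analytic non-vanishing theorem \cite[Theorem~1.2]{BT}, stated below as Theorem~\ref{mixed}. Lemma~\ref{lognonzero} is due to Burungale--Skinner--Wan \cite{BSW}, and we recall its proof.

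\subsection{Cases not covered}
We do not treat forms with non-trivial character, forms of higher weight, or totally real base fields. In each case we lack either the formula for the period in terms of Heegner points or the auxiliary twists of Section~\ref{sec:fields}.

\subsection{Conventions}
We fix an isomorphism $\C\cong\bar\Q_p$ inducing $\fp$, and use it to view complex numbers in $\C_p$. Let $\kk$ be a sufficiently large finite extension of $\Q_{f,\fp}$ with ring of integers $\cO$. Put $V=V_\fp(f)\otimes\kk$ and $R_b=\kk[t]/(t^b)$. The cyclotomic character $\eps=\det V$ has Hodge--Tate weight $1$, Frobenius elements are arithmetic, and $c$ is complex conjugation. We write $\eta_K$ for the character of a quadratic field $K$, and $G_{K,S}$ for the Galois group unramified outside a finite set $S$ of rational primes, which always contains the primes of ramification and $p$.

\section{Selmer groups and auxiliary fields}\label{sec:fields}

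\subsection{Greenberg's Selmer groups}
Over any local field, $\H^0$ and $\H^2$ of $V$ and of its finite order twists vanish, and so does $\H^1$ away from $p$. The space $\H^1(\Q_p,V)$ is a plane with a non-degenerate symmetric pairing, and $\H^1_f(\Q_p,V)$ is one of its two isotropic lines.

\begin{lemma}[\cite{BSW}]\label{lognonzero}
If $f$ has analytic rank $1$, then $\loc_p$ is non-zero on $\H^1_f(\Q,V)$.
\end{lemma}
\begin{proof}
Let $y\in A_f(\Q)$ have infinite order. We must show $\log_{\omega_f}(y)\ne0$. Otherwise the $p$-adic analytic subgroup theorem \cite{FP} gives a non-zero abelian subvariety over $\bar\Q$ whose Lie algebra is killed by $\omega_f$. The sum of its translates under the Hecke algebra has the same property. Since $\Q_f$ is totally real, every embedding of $\Q_f$ occurs in the Lie algebra of this sum. But $\omega_f$ is non-zero on the eigenline for the given embedding.
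\end{proof}

Let $K$ be imaginary quadratic with $p=v\bar v$ split. For $w\in\{v,\bar v\}$ put
\[
\Sel_w(K,V)=\ker\bigl(\H^1(G_{K,S},V)\to\H^1(K_w,V)\bigr).
\]

\begin{lemma}\label{Greenberg}
Suppose that $\H^1_f(K,V)=\kk a$ has dimension $1$.
\begin{enumerate}[(i)]
\item If $\loc_va\neq0$, then $\Sel_v(K,V)=\Sel_{\bar v}(K,V)=0$.
\item If $\loc_va=0$ and $a^c=a$, then $\H^1(G_{K,S},V)$ has a basis $a,h,h^c$ with $\Sel_{\bar v}(K,V)=\langle a,h\rangle$ and $\Sel_v(K,V)=\langle a,h^c\rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) A class trivial at one prime above $p$ is orthogonal to $a$ at the other, by reciprocity. So it is a multiple of $a$, and hence zero.

(ii) By Poitou--Tate duality, $\H^1(G_{\Q,S},V)$ and $\H^1(G_{\Q,S},V\otimes\eta_K)$ each map onto an isotropic line of $\H^1(\Q_p,V)$, with kernels $\kk a$ and $0$. Neither line is $\H^1_f$, so the two lines coincide. Choose classes $h^+,h^-$ in these two groups with opposite non-zero images at $\bar v$, and take $h=h^++h^-$.
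\end{proof}

\subsection{Parity}
For odd $p$ the next result is due to Nekov\'a\v r \cite{Ne13}. The following variant of his method also covers $p=2$.

\begin{proposition}\label{parity}
The root number of $f$ is $(-1)^{\dim\H^1_f(\Q,V)}$.
\end{proposition}
\begin{proof}
By \cite{FH}, choose $K$ in which all primes dividing $2Np$ split, such that $f\otimes\eta_K$ has analytic rank at most $1$. The root numbers of $f$ and $f\otimes\eta_K$ are opposite. By \eqref{GZK} it suffices to show that $\dim\H^1_f(K,V)$ is odd.

Let $\alpha$ be a character of the anticyclotomic $\Z_p$-extension of $K$. The representation $\Ind_K^\Q(V\otimes\alpha)$ has a lattice with a perfect alternating pairing into $\cO(1)$. The subspace $\H^1(K_v,V\otimes\alpha)$ of its cohomology at $p$ is its own orthogonal complement. The number $g(\alpha)=\dim\Sel_{\bar v}(K,V\otimes\alpha)$ takes a constant value $g$ outside a finite set of $\alpha$.

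Let $\alpha$ have finite order, and let $\alpha'\equiv\alpha\pmod{p^j}$ lie outside that set. Consider the Selmer groups of the divisible modules attached to $\alpha$ and $\alpha'$. Their $p^j$-torsion subgroups agree up to groups of order bounded independently of $j$, because the local $\H^0$ and $\H^2$ vanish at $\alpha$. Hence the group for $\alpha'$, modulo its divisible part, has $g(\alpha)-g$ cyclic factors whose length grows with $j$, and its other factors are bounded. It carries a perfect skew-symmetric pairing \cite{Fl}. So $g(\alpha)-g$ is even.

The cohomology at $p$ is a quadratic space of dimension $4$. It contains three Lagrangians: the image of global cohomology, the Bloch--Kato condition, and $\H^1(K_v,V\otimes\alpha)$. The last two meet in a line. The parity relation for three Lagrangians \cite[\S2]{KMR} gives
\[
\dim\H^1_f(K,V\otimes\alpha)\equiv g(\alpha)+1\equiv g+1\pmod 2 .
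\]
Thus the left side has the same parity for all $\alpha$ of finite order.

By \cite[Theorem~4.1]{CV}, for some such $\alpha$ the $\alpha$-component of a Heegner point of $p$-power conductor is non-zero. By \cite[Theorem~3.2]{Ne07} the left side is then $1$, provided $f$ has no complex multiplication by a subfield of the anticyclotomic extension. Such a subfield would have discriminant dividing $N$. This forces $p=2$ and the subfield to be $\Q(\sqrt{-1})$ or $\Q(\sqrt{-2})$. But the id\`ele $-1$ at $v$ acts non-trivially on these two fields and trivially on the $\Z_2$-extension.
\end{proof}

\subsection{Choice of fields}\label{choice}
\begin{theorem}[{\cite[Theorem~1.2]{BT}}]\label{mixed}
Let $g_1,g_2$ be distinct newforms of weight $2$ and trivial character. Let $\Sigma$ be a finite set of primes containing $2$ and the primes dividing their levels. Suppose that for the imaginary quadratic fields $K$ in which $\Sigma$ splits, $g_1\otimes\eta_K$ and $g_2\otimes\eta_K$ have root numbers $+1$ and $-1$. Then $L(g_1\otimes\eta_K,1)L'(g_2\otimes\eta_K,1)\ne0$ for infinitely many such $K$.
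\end{theorem}

From now on $\dim\H^1_f(\Q,V)=r\in\{0,1\}$, so $f$ has root number $(-1)^r$. By \cite{FH}, choose an imaginary quadratic field $K'$ of discriminant $D'$, in which the primes dividing $2Np$ split, such that $f'=f\otimes\eta_{K'}$ has analytic rank $1-r$. By Theorem~\ref{mixed}, choose $K$ of discriminant $D$, in which the primes dividing $2NpD'$ split, such that $f\otimes\eta_K$ and $f'\otimes\eta_K$ have analytic ranks $1-r$ and $r$. Put
\[
F=\Q(\sqrt{DD'}),\qquad L=KK'.
\]
Then $F$ is real quadratic, $L/F$ is unramified at all finite places, and the primes dividing $2Np$ split completely in $L$. Since $DD'$ is prime to $N$, the restriction of $V$ to $G_L$ is absolutely irreducible. Let $S$ contain the primes dividing $2NpDD'$, and enough further primes for the $S$-class group of $K$ to be trivial.

By \eqref{GZK} and Lemmas~\ref{lognonzero} and~\ref{Greenberg},
\begin{equation}\label{twistzero}
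\Sel_v(K,V\otimes\eta_{K'})=\Sel_{\bar v}(K,V\otimes\eta_{K'})=0 ,
\end{equation}
and $\H^1_f(K,V)=\kk a$ is a line. Define
\[
b=1\ \text{ if }\loc_va\ne0,\qquad b=3\ \text{ if }\loc_va=0 .
\]
If $b=3$, then $r=1$ by Lemma~\ref{lognonzero}, and so $a^c=a$.

\section{The tame deformation}\label{sec:tame}

\subsection{Limits of Galois cohomology}
Fix a non-principal ultrafilter on the positive integers $n$. All limits and ultraproducts $\prod^*$ refer to it; compare \cite{Sw}.

Let $\bG=\prod^*G_n$ for profinite groups $G_n$. A function on $\bG^i$ with values in a finite-dimensional $\kk$-space is \emph{admissible} if it has the form $(\sigma_n)\mapsto\lim c_n(\sigma_n)$, with the $c_n$ continuous and uniformly bounded. For a representation $M$ with admissible matrix coefficients, $\H^i(\bG,M)$ denotes the cohomology of admissible cochains. It has long exact sequences and cup products.

If $T\subset M$ is a stable lattice, the $T$-valued admissible cochains form the complex $\varprojlim_j\prod^*C^\bullet(G_n,T/p^j)$. For the Galois groups below, $\H^i(G_n,T/p^j)$ has order bounded in $n$. Therefore
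\[
\H^i(\bG,M)=\kk\otimes_\cO\varprojlim_j\textstyle\prod^*\H^i(G_n,T/p^j).
\]
In particular we recover continuous cohomology when $G_n$ and the action are constant, and the global reciprocity law holds in the limit.

\subsection{Auxiliary primes}
Let $L_n$ be generated over $L$ by $\mu_{p^n}$ and the $p^n$-th roots of the $S$-units of $K$, and put $L_\infty=\bigcup L_n$. Call $\gamma\in G_{K,S}$ \emph{suitable} if it fixes $L_\infty$ and $\det(1-\gamma\mid V)\ne0$.

Suitable elements exist. Otherwise $G_{L_\infty}$ acts unipotently on $V$, hence trivially, as it is normal. Since $G_L$ acts on the Kummer part of $\Gal(L_\infty/L)$ through $\eps$, that part acts quasi-unipotently on $V$, hence through a finite group. Then $V$ is a sum of powers of $\eps$ on an open subgroup, which contradicts the Weil bounds.

Given a suitable $\gamma$, choose distinct primes $q_n\notin S$ that split completely in $L_n$, and primes $\fq_n\mid q_n$ of $K$ whose Frobenius elements tend to $\gamma$. A surjection $(\cO_K/\fq_n)^\times\to\Delta_n:=\Z/p^n$ kills the $S$-units. So it extends to an id\`ele class character that is trivial at the places above $S$ and unramified outside $\fq_n$. Composing with $z\mapsto z/\bar z$ gives a ring class character
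\[
\tau_n\colon G_K\to\Delta_n
\]
of conductor $q_n$, trivial on the decomposition groups above $S$. We often drop the index $n$ from $q_n$ and $\fq_n$. Note that $q_n\to1$ in $\Z_p$.

Put $\bG_K=\prod^*G_{K,S\cup\{q_n\}}$ and define $\bG_L$ likewise. Put $\tau=\lim\tau_n\colon\bG_K\to\Z_p$ and $\nu=(1+t)^\tau$. Since $\gamma$ has no eigenvalue $1$, all the local cohomology of $V$ at the primes above $q$ vanishes in the limit. Hence $\H^1(\bG_K,V)=\H^1(G_{K,S},V)$. The same holds for $V\otimes\eta_{K'}$.

For $w\in\{v,\bar v\}$, let $\Sel_w(L,V\otimes R_b(\nu^{\pm1}))$ be the group of classes in $\H^1(\bG_L,V\otimes R_b(\nu^{\pm1}))$ that vanish at the places above $w$. Define it over $K$ in the same way.

\subsection{The upper bound}
\begin{proposition}\label{upper}
For some suitable $\gamma$, we have $\dim_\kk\Sel_w(L,V\otimes R_b(\nu^{\pm1}))<b$ for both $w$ and both signs.
\end{proposition}
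\begin{proof}
By \eqref{twistzero} and d\'evissage we may replace $L$ by $K$. By complex conjugation and the involution $1+t\mapsto(1+t)^{-1}$ we may take $w=\bar v$ and the sign $+$. For $b=1$ apply Lemma~\ref{Greenberg}(i).

Let $b=3$. We will choose $\gamma$ so that no non-zero class of $\Sel_{\bar v}(K,V)$ lifts to $\Sel_{\bar v}(K,V\otimes R_2(\nu))$. Every class over $R_j$ with $j\geq2$ is then $t$ times a class over $R_{j-1}$. That class is again trivial at $\bar v$, because $\nu$ is trivial there. So the dimension is at most $2$.

Represent $\H^1(G_{K,S},V)$ by a space $Z$ of cocycles. Let $x,y\in Z$ be trivial at $\bar v$ and at $v$ respectively. The class $x\cup y\in\H^2(G_{K,S},\kk(1))$ is locally trivial, hence zero. Write $x\cup y=dm$, with $m$ bilinear in $(x,y)$. For suitable $\gamma$ put
\[
h_\gamma(x,y)=\langle(\gamma-1)^{-1}x(\gamma),y(\gamma)\rangle-m(\gamma).
\]
Suppose $x+tx'$ is a lift, so that $dx'=-\tau\cup x$. Then $x'\cup y-\tau\cup m$ is a $2$-cocycle, and its local invariants above $S$ vanish. At $\fq$ we have $x=d\beta$ with $\beta=(\gamma-1)^{-1}x(\gamma)$. There $x'-\tau\cup\beta$ is a cocycle, hence a coboundary. So the $2$-cocycle is locally cohomologous to $\tau\cup(\beta\cup y-m)$. The second factor is an unramified homomorphism with value $h_\gamma(x,y)$ at Frobenius. The invariant at $\fq$ is thus a fixed non-zero multiple of $h_\gamma(x,y)$. By conjugation, the invariant at $\bar\fq$ is the same multiple of $\pm h_{c\gamma c}(x,y)$. By reciprocity, it suffices to make both pairings $h_\gamma\pm h_{c\gamma c}$ non-degenerate.

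Let $G_0\subset G_L$ be the kernel of $V$, and let $z=[\sigma_1,\sigma_2]$ with $\sigma_i\in G_0$. Then $\gamma z$ is suitable. The cochain identity for $m$ gives $h_{\gamma z}=h_\gamma+s_z$, where
\[
s_z(x,y)=\langle x(\sigma_1),y(\sigma_2)\rangle+\langle y(\sigma_1),x(\sigma_2)\rangle .
\]
This is a symmetric form on $Z$, and $s_{czc}(x,y)=-s_z(x^c,y^c)$.

The image of $G_K$ contains a non-trivial homothety \cite{Bo}, so $Z$ injects into $\Hom(G_0,V)$. As $V$ is absolutely irreducible, the evaluations at elements of $G_0$ span $\Hom(Z,V)$. So the $s_z$ span all symmetric forms, and their integral combinations are Zariski dense.

Take the symmetric form $s$ with $s(a,h)=1$ and all other entries zero in the basis $a,h,h^c$. Both pairings $s(x,y)\pm s(x^c,y^c)$ on $\langle a,h\rangle\times\langle a,h^c\rangle$ are non-degenerate. So the two determinants in question are non-zero polynomials in the variation of $h_\gamma$. Multiplying $\gamma$ by a product of commutators, we can make both non-zero.
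\end{proof}

We fix such a $\gamma$.

\section{Toric periods}\label{sec:periods}

\subsection{Definition}\label{defperiod}
Let $\pi,\pi'$ be the automorphic representations of $f,f'$, and let $\pi_F$ be the base change of $\pi$ to $F$. Let $(E,E',\sigma)$ be one of
\[
(\Q,K,\pi),\qquad(\Q,K,\pi'),\qquad(F,L,\pi_F).
\]
Identify $\GL_2(E)$ with $\GL_E(E')$. It contains the torus $E'^\times$, which fixes a CM point whose type is induced from $K\subset\C$. Label $v$ so that $E'\otimes_KK_v$ is the multiplicative part of its Tate module. At infinity we always use the holomorphic vector of weight $2$ at this point.

Let $\chi_0$ be an everywhere unramified id\`ele class character of $K$, trivial on $\A_\Q^\times$, whose infinity type is inverse to the character of $K_\infty^\times$ on this vector. Let $\cG$ be the Galois group of the ring class field of conductor $p^\infty$. The inverse $\xi_0$ of the $p$-adic avatar of $\chi_0$ is a character of $\cG$, and $\chi_0\xi_0$ is trivial at the finite places not above $p$. We view characters $\xi$ of $\cG\times\Delta_n$ as id\`ele class characters of $K$, and of $L$ through the norm.

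Let $\bff$ be a vector in the product of the $\sigma_u$ for $u\nmid p\infty$. It is spherical at $q=q_n$ for large $n$. For $\xi$ of finite order, define $\bff_\xi\in\sigma$ by using the following vector at each $u\mid pq$. We take the Kirillov model for the Borel subgroup fixing the line in $E'_u$ that lies above $v$ or $\fq$. In it we take the function supported on $\cO_u^\times$, equal to $1$ at $1$, on which $\cO_{E'_u}^\times$ acts through $\xi^{-1}$. Put
\[
\sP_n(\bff,\xi)=\int_{E'^\times\A_E^\times\backslash\A_{E'}^\times}\bff_\xi(z)\,\chi_0\xi(z)\,dz .
\]
For $\pi$ and $\pi'$ we use the new vectors attached to Heegner points, with the canonical subgroup as level structure at $p$. We write $\sP_n(f,\xi)$ and $\sP_n(f',\xi)$ for these periods.

The form $f_\xi$ has $\bq$-expansion $\sum_{(j,pq)=1}\xi_p(j)\xi_q(j)a_j\bq^j$, where $\xi_p,\xi_q$ are local components of $\xi$. Up to a constant independent of $n$, the period is a weighted sum of its values at a fixed set of ordinary CM points, one for each ideal class. By the $\bq$-expansion principle, $\sP_n(f,\cdot)$ is a measure on $\cG\times\Delta_n$, bounded uniformly in $n$. The same holds for $f'$.

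Let $\mathbf B$ be the field of bounded sequences in $\C_p$ modulo those tending to $0$. Consider a uniformly bounded sequence of measures on $\cG\times\Delta_n$. Integrating against $\xi_0$ on $\cG$ gives a bounded sequence in $\C_p[\Delta_n]$. Sending $[j]$ to $(1+t)^j$ then gives a power series in $\mathbf B[[t]]$, which we call the \emph{limit series}. This operation is a ring homomorphism, and it kills the norm elements of the $\Delta_n$. Let $\cL(t)$ be the limit series of $\sP_n(f,\cdot)$.

\subsection{Vanishing}
\begin{proposition}\label{vanishing}
If the Heegner point $y_K\in A_f(K)$ is torsion, then $t^b\mid\cL(t)$.
\end{proposition}
\begin{proof}
We first express $\cL$ through logarithms, following \cite{BDP} and \cite[\S1.2.3]{BT}. At $\xi_0$, the form $f_\xi$ becomes the twist, by the character of $\Delta_n$ at $q$, of the $p$-adic modular function
\[
f^\flat=\sum_{p\nmid j}j^{-1}a_j\bq^j .
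\]
Twisting is a sum of translations by $i/q$, weighted by the Fourier transform of the character. The weight of $i=0$ is a multiple of the norm element. The other translations carry our CM points to the Galois conjugates of a Heegner point $x_n$ of conductor $q$. So, up to a Gauss sum and a constant, $\cL(t)$ comes from $\sum_\sigma[\pm\tau_n(\sigma)]f^\flat(x_n^\sigma)$.

On the ordinary locus with canonical level structure, put $\ell(x)=\log_{\omega_f}(x-\infty)$. On each residue disc this is an analytic primitive of $\omega_f$; for $p\mid N$ see \cite[\S3]{KRZ}. Let $\varphi$ be the Frobenius operator, and let $U$ be the average over the fibres of Frobenius. The Hecke relation at $p$ reads $pU\ell+\delta\varphi\ell=a_p\ell$, where $\delta=1$ if $p\nmid N$ and $\delta=0$ otherwise. Hence
\[
(1-\varphi U)\ell=\ell-p^{-1}a_p\varphi\ell+p^{-1}\delta\varphi^2\ell .
\]
This function has the same differential as $f^\flat$. So their difference is constant on residue discs, and it is killed by $U$. Each fibre of Frobenius lies in one residue disc, so the difference is zero. On the $x_n^\sigma$, Frobenius acts through the decomposition group at $v$, on which $\tau_n$ is trivial. Therefore $\cL(t)$ is a multiple of the series of
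\begin{equation}\label{logs}
\sum_\sigma[\pm\tau_n(\sigma)]\log_{\omega_f}(x_n^\sigma-\infty).
\end{equation}

By Shapiro's lemma, the Kummer classes of the points $x_n-\infty$ give a class $\kappa\in\H^1(\bG_K,V\otimes R_3(\nu))$. Its localizations above $p$ lie in $\H^1_f(\Q_p,V)\otimes R_3$. Up to the involution of $R_3$, the series \eqref{logs} modulo $t^3$ is the logarithm of $\loc_v\kappa$.

By the norm relation, $\kappa\bmod t$ is $(\tr\gamma-2)$ times the class of $y_K$, which is zero. This proves the case $b=1$.

Let $b=3$, and write $\kappa=t\kappa'$. Then $\kappa'\bmod t$ lies in $\H^1_f(K,V)=\kk a$. Since $f$ has root number $-1$, the point $(x_n-\infty)^c$ is a Galois conjugate of $x_n-\infty$ in $A_f$, up to torsion \cite[Proposition~5.3]{Gr}. Also, $c$ sends $t$ to $-t+O(t^2)$. So $c$ acts on $\kappa'\bmod t$ by $-1$. As $a^c=a$, this class vanishes. Hence $\kappa=t^2\kappa''$ with $\kappa''\in\kk a$, and $\loc_v\kappa=0$.
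\end{proof}

\subsection{Base change}
\begin{proposition}\label{basechange}
Fix a vector $\bff$ for $\pi_F$. Let $C_n$ be uniformly bounded measures on $\cG\times\Delta_n$, and let $g_n\in\cG\times\Delta_n$. Suppose that $C_n(\xi)=\xi(g_n)\sP_n(\bff,\xi)$ for all finite order $\xi$ that are non-trivial on $\Delta_n$. Then the limit series of $C_n$ is divisible by $\cL(t)$.
\end{proposition}
\begin{proof}
Put $\chi=\chi_0\xi$, and let $\jmath\in\GL_E(E')$ be the conjugation of $E'/E$. The period of $\jmath\bff_\xi$ against $\chi^{-1}$ equals that of $\bff_\xi$ against $\chi$. In each of our three cases, Waldspurger's formula \cite{Wa} therefore gives
\[
\sP_n(\bff,\xi)^2=\mathrm{const}\cdot L(\tfrac12,\sigma_{E'}\otimes\chi)\prod_u\alpha_u(\chi).
\]
Here $\alpha_u$ is the normalized local toric integral of the matrix coefficient of $\bff_{\xi,u}$ and $\jmath\bff_{\xi,u}$.

The archimedean factors are constant. Away from $pq\infty$ the character $\chi$ is unramified. So the product of the $\alpha_u$ over those places is $\chi(\Xi)$, for a fixed element $\Xi$ of the complex group algebra of the prime-to-$p$ ideals of $K$. For $f$ and $f'$, call these elements $\Xi_f$ and $\Xi_{f'}$. They are non-zero at the trivial character, since the new vector is a test vector \cite{GP}.

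The $L$-value for $\pi_F$ is the product of those for $\pi$ and $\pi'$. The primes $p$ and $q$ split in $F$ and in $K'$. So the local data at the two places of $F$ above each of them are the local data for $\pi$ and $\pi'$. A change of additive character only multiplies a period by a constant and by a value of $\xi$. Hence, for some fixed $\Xi$ and some $g_n'$,
\[
\chi(\Xi_f\Xi_{f'})\,C_n(\xi)^2=\xi(g'_n)\,\chi(\Xi)\,\sP_n(f,\xi)^2\,\sP_n(f',\xi)^2 .
\]
Both sides are uniformly bounded measures, and they differ by a multiple of the norm element of $\Delta_n$. Now pass to limit series. The factor $\chi(\Xi_f\Xi_{f'})$ becomes a unit of $\mathbf B[[t]]$, because $\chi_0\xi_0$ is trivial away from $p$.
\end{proof}

\section{A theta measure on $\mathrm U(3,1)$}\label{sec:theta}

\subsection{The dual pair}
Let $B$ be the quaternion algebra over $F$ ramified exactly at the two real places. Embed $L$ in $B$, and choose a maximal order containing $\cO_L$. As a right $L$-space with the reduced norm, $B$ is a definite Hermitian plane. Its unitary group is
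\[
\sH=\{(g,z)\in B^\times\times L^\times:\Nm g\cdot\Nm z=1\}/F^\times ,
\]
acting by $x\mapsto gxz$. Through $z$, the characters $\chi_0\xi$ become characters of $\sH(\A_F)$ that factor through the determinant. Through $g$, the Jacquet--Langlands transfer $\pi^B$ of $\pi_F$ gives functions $\phi$ on $\sH(F)\backslash\sH(\A_{F,f})$. A non-zero $\phi\in\pi^B$ gives a non-zero function, because $\pi_F$ is not isomorphic to its twist by the character of $L/F$.

Let $W_0$ be $B$ as a left $L$-space, with its Hermitian form multiplied by $\sqrt D$. Add a hyperbolic plane to get the skew-Hermitian space $W=W_0\oplus Le\oplus Le'$. The group $\sG=\mathrm U(W)$ has signature $(3,1)$ at both real places. Both $\sH$ and $\sG$ are unramified at all finite places.

Let $\omega$ be the Weil representation of $\sH\times\sG$ with trivial splitting characters \cite{Ku}. We choose the additive character to be unramified at $p$, and with the sign that gives $W_0$ the CM type of \S\ref{defperiod}. Let $\cS$ be the finite part of $\omega$. At a split place $u$, it is the space $\cS(M_{2\times4}(F_u))$ with
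\begin{equation}\label{linear}
\omega(h,g)\Phi(x)=|\det h|^{-2}|\det g|\,\Phi(h^{-1}xg).
\end{equation}
We write $x=(x_1,x_2,x_3,x_4)$ in columns. The columns $x_1,x_2$ belong to a fixed orthogonal decomposition $W_0=W_1\oplus W_2$, and $x_3,x_4$ belong to the hyperbolic plane. The Fourier transform from $x_4$ to a variable $y$ gives the mixed model. Globally this model is $\cS=\cS(B_{\A_f})\otimes\cS_0$, where $\cS_0$ is the Weil representation $\omega_0$ of $\sH\times\mathrm U(W_0)$. The local coordinate on $B_u$ is $(x_3,y)$.

Put $W^\mu=(W_0\otimes_KK_v)\oplus(Le\otimes\Q_p)$, and let $P\subset\sG(F_p)$ be its stabilizer. At $u\mid p$ we choose \eqref{linear} so that the mixed model is the Schr\"odinger model for the Lagrangian $B\otimes W^\mu$. Then $P_u$ is the upper parabolic with Levi $\GL_3\times\GL_1$. Its radical $\cN_u$ acts by multiplication by the additive characters of $(\langle x_i,y\rangle)_{i\le3}$.

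\subsection{$p$-adic modular forms}\label{padicforms}
The Shimura variety of $\sG$ is a union of components of a PEL moduli space. Let $\mathrm{Ig}$ be the set of its $\bar\Q_p$-points, at infinite level, where the abelian variety has good ordinary reduction and the level structure carries $W^\mu$ to the multiplicative part of the Tate module. The group $\sG(\A_{F,f}^p)\times P$ acts on $\mathrm{Ig}$.

At these points the differentials have a canonical integral basis. So the coordinates of a holomorphic form of any level are bounded functions on $\mathrm{Ig}$. We consider weights $(k_1,k_2,k_3;k)$, the same at both real places. Let $\cV$ be the closure of the span of these functions for the supremum norm. We use the following standard facts \cite[Chapter~8]{Hi}.
\begin{itemize}
\item The map from forms to $\cV$ is equivariant for $\sG(\A_{F,f}^p)$. It is equivariant for $P$ up to the algebraic action of $P$ on the weight.
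\item For $u\mid p$, let $U_u$ be the action of $\diag(1,1,1,p^{-1})$ on $\cV$, followed by the average over $\cN_u(\Z_p)$. On $\cN(\Z_p)$-invariant elements it does not increase the norm. On forms it is $p^k$ times the corresponding operator for the smooth action.
\item Constant terms at the cusps of $\mathrm{Ig}$ are bounded functionals. So are the Fourier coefficients of the restriction to $\SL_2=\mathrm{SU}(Le\oplus Le')$.
\end{itemize}
Let $M_1\subset\cV$ be the space of sections of the determinant $\lambda$ of the Hodge bundle, of all levels. Their weight is $(1,1,1;1)$. Put
\[
\cK_p(m)=\prod_{u\mid p}\Bigl\{g\in\GL_4(\Z_p):g\equiv\begin{pmatrix}1_3&*\\0&*\end{pmatrix}\bmod p^m\Bigr\}.
\]

\begin{lemma}\label{lifting}
Let $\mathscr F\in M_1$ have level $\cK^p\cK_p(m)$, with $\cK^p$ neat, and norm at most $1$. Suppose that its constant terms at the cusps of $\mathrm{Ig}$ are divisible by $p^s$, where $s\le m$. Then $\mathscr F$ is congruent modulo $p^s$ to a coordinate of a cusp form of the same level. Its weight can be taken with $k_1>k_2>k_3\gg0$, $k\gg0$ and $k\equiv1\pmod{(p-1)p^s}$. One weight serves for finitely many such $\mathscr F$.
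\end{lemma}
\begin{proof}
Let $\mathfrak X$ be the formal toroidal compactification of the Igusa variety of this level, with boundary $\mathfrak D$. Modulo $p^s$, the form $\mathscr F$ is a section of $\lambda(-\mathfrak D)$. The rank $3$ part of the Hodge bundle is trivialized modulo $p^s$. So is the $(p-1)p^s$-th power of the rank $1$ part. Choose a weight as in the statement, with automorphic bundle $\mathcal E$. Then $\mathscr F$ is a coordinate of a section of $\mathcal E(-\mathfrak D)/p^s$.

The ordinary locus of the minimal compactification is affine, and the higher direct images of $\mathcal E(-\mathfrak D)$ on it vanish \cite[Theorem~8.2.1.2]{Lan}. So this section lifts to $\mathfrak X$.

Let $\mathbf h$ be a lift of a power of the Hasse invariant, of weight divisible by $(p-1)p^s$, with $\mathbf h\equiv1\pmod{p^s}$ on $\mathrm{Ig}$. Consider the affinoid $\{|\mathbf h|=1\}$ in the minimal compactification of level $\cK^p\cK_p(m)$. The Igusa locus is a union of its connected components, so we can extend our section by zero. Algebraic sections of the coherent sheaf of cusp forms over the affine variety $\{\mathbf h\neq0\}$ are dense among its sections over the affinoid. They are cusp forms divided by powers of $\mathbf h$, and the lemma follows.
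\end{proof}

\subsection{Boundedness of theta series}
For $\Phi\in\cS$, let $\theta(\Phi)\in M_1$ be the theta series with the Gaussian at infinity. Let $\|\Phi\|$ be the $p$-adic supremum norm in a Schr\"odinger model, taken at $p$ to be the mixed model. The choice of model at a prime $\ell\ne p$ only affects the norm by a constant. Indeed, the metaplectic group at $\ell$ acts by matrices with entries in $\Z[\ell^{\pm1/2},\mu_{8\ell^\infty}]$.

\begin{lemma}\label{bounded}
There is a constant $C$ with $\|\theta(\Phi)\|\le C\|\Phi\|$ for all $\Phi\in\cS$.
\end{lemma}
\begin{proof}
Choose a rational Lagrangian $Y$ in the symplectic space $B\otimes_LW$. Up to roots of unity, $\theta(\Phi)^2$ is the pull-back of the Siegel modular form $(\sum_x\Phi(x)e^{\pi i\,{}^txZx})^2$ of weight one, where $\Phi$ is written in the model for $Y$. Its Fourier coefficients are bounded by the square of the supremum of $\Phi$.

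The same bound holds for its values at all ordinary points whose level structure carries $Y\otimes\Q_p$ to the multiplicative part. To see this, substitute $p^mZ$ for $Z$. The form becomes a section on a layer of the Siegel Igusa tower, which is irreducible \cite[V.7]{FC}, so the $\bq$-expansion principle applies.

Finally, fix an element of the symplectic group over $\Q_p$ that carries $B\otimes W^\mu$ to $Y\otimes\Q_p$. It moves the image of $\mathrm{Ig}$ into this set of points, and it interchanges the two Schr\"odinger models at $p$. Both norms change by fixed constants.
\end{proof}

Thus $\theta$ extends to $\Phi$ that are continuous and compactly supported at $p$. The same proof shows that the theta functional $\vartheta$ on $\cS_0$ is bounded, since it is evaluation at an ordinary CM point. The same holds for each $L$-subspace of $B\otimes_LW_0$.

Let $\Omega$ be the open set in the mixed model at $p$ where $\det(x_1,x_2)$ is invertible. Let $\Phi_p$ be continuous, compactly supported in $\Omega$, and invariant under an open subgroup of $\sH(F_p)$. For a continuous character $\xi$ of $\cG$, put $\Phi_\xi=\xi_p(\det(x_1,x_2))\Phi$, where $\xi_p$ is the character of $\sH(F_p)$ viewed on the determinant. Define
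\begin{equation}\label{lift}
\Theta(\phi,\Phi,\xi)=\int_{\sH(F)\backslash\sH(\A_{F,f})}\phi(h)\,\chi_0\xi(h)\,\theta(\omega(h)\Phi_\xi)\,dh\ \in\cV .
\end{equation}
The character $\chi_0$ cancels the action of $\sH(F_\infty)$ on the Gaussian, so the integrand is $\sH(F)$-invariant. It is also right invariant under an open subgroup that does not depend on $\xi$. So \eqref{lift} is a finite sum, and it is a bounded measure in $\xi$. For $\xi$ of finite order it is a classical theta lift.

We call $(\phi,\Phi)$ \emph{standard at $p$} if, for an open subgroup $\cK'\subset\GL_2(\cO_{F,p})$ fixing $\phi$,
\[
\Phi_p=\mathbf 1_{\cK'}(x_1,x_2)\,\mathbf 1(x_3)\,\mathbf 1(y),
\]
where $\mathbf 1$ is the indicator function of the integral lattice.

\subsection{Non-vanishing}
For $u\mid N$ with $u\nmid p$, let $c_u$ be the conductor exponent of $\pi_{F,u}$. Let $\cK_u\subset\GL_4(\cO_u)$ be the mirabolic subgroup of level $c_u$. For $u\nmid Np$, let $\cK_u\subset\sG(F_u)$ be hyperspecial.

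\begin{proposition}\label{nonvanishing}
There is a pair $(\phi,\Phi)$, standard at $p$, with $\Phi$ invariant under all these $\cK_u$, such that $\Theta(\phi,\Phi,\xi_0)\ne0$.
\end{proposition}
\begin{proof}
We take $\phi$ to be a new vector away from $p$.

\emph{Step 1: the conditions away from $p$.} Suppose $\Theta(\phi,\Phi,\xi_0)\neq0$ for a pure tensor $\Phi$ that is standard at $p$.

Let $u$ be inert, so that $u\nmid2Np$. We may average $\Phi_u$ over the maximal compact subgroup of $\sH(F_u)$ fixing $\phi$. The invariants of that subgroup are generated under $\sG(F_u)$ by the spherical Schwartz function \cite[Chapter~5]{MVW}. So we may take $\Phi_u$ spherical.

Let $u\nmid p$ be split. As $\Phi_u$ varies, the lifts span a quotient of the maximal $\pi_{F,u}$-isotypic quotient of \eqref{linear}, taken as a $\GL_4$-module. In the filtration by the rank of $x$, the strata of rank $0$ and $1$ involve an exponent of absolute value at least $3/2$. They do not contribute, as $\pi_{F,u}$ is tempered. So this module is the normalized induction of $\pi_{F,u}\otimes\mathbf 1_{\GL_2}$; compare \cite{Mi}. It is irreducible \cite{Be} and has a non-zero $\cK_u$-fixed vector. So we may take $\Phi_u$ to be $\cK_u$-invariant.

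\emph{Step 2: the condition at $p$.} On $\Omega$ use the coordinates $(x_1,x_2)$, then $(x_1,x_2)^{-1}x_3$, then $(\langle x_1,y\rangle,\langle x_2,y\rangle)$. The group $\sH(F_p)$ acts only on the first. The subgroup of $P$ fixing $x_1,x_2$ translates and dilates the second. It also dilates the third and multiplies by its characters. So the standard functions generate all locally constant compactly supported functions on $\Omega$. These operations preserve the vanishing of \eqref{lift}, and so do uniform limits and translation by $\sH(\A_{F,f})$.

It therefore suffices to find some $\Phi$ with $\Theta(\phi,\Phi,\xi_0)\ne0$, for a single translate $\phi$. We choose the translate with $\phi(1)\ne0$.

\emph{Step 3: a Fourier coefficient.} Let $\mathsf T\cong L^1$ be the stabilizer of $1\in B$ in $\sH$, and put $[\mathsf T]=\mathsf T(F)\backslash\mathsf T(\A_{F,f})$. The group $\sH(F)$ is transitive on the vectors of norm $1$. So the corresponding Fourier coefficient of the restriction of \eqref{lift} to $\SL_2$ unfolds to
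\[
\int_{\mathsf T(\A_{F,f})\backslash\sH(\A_{F,f})}\int_{[\mathsf T]}\phi(zh)\,\chi_0\xi_0(zh)\,\vartheta\bigl(\omega_0(zh)\Phi_{\xi_0}(h^{-1}1,\cdot)\bigr)\,dz\,dh .
\]
Let $\Psi$ be a function in the completion of $\cS_0$, supported at $p$ where $\det(x_1,x_2)$ is invertible. Assume that it transforms by $\xi_0^{-1}$ under an open subgroup of $\mathsf T(\A_{F,f})$. At finitely many places, extend $\Psi$ equivariantly under a small open subgroup of $\sH$ to a function supported near $1\in B_u$. At the other places, the integral vectors of norm $1$ form a single orbit of the maximal compact subgroup. This gives a $\Phi$ for which the coefficient is a non-zero multiple of
\begin{equation}\label{coefficient}
\int_{[\mathsf T]}\phi(z)\,\chi_0\xi_0(z)\,\vartheta(\omega_0(z)\Psi)\,dz .
\end{equation}

Write $B=L\oplus L^\perp$, and decompose $B\otimes W_0$ as the sum of $L\otimes W_0$, $L^\perp\otimes W_1$ and $L^\perp\otimes W_2$. Accordingly $\vartheta=\vartheta_0\otimes\vartheta_1\otimes\vartheta_2$. On $\mathsf T$ we can write $\chi_0\omega_0=1\otimes\omega_1\otimes\omega_2$, where $\omega_i$ is a Weil representation twisted so that $\vartheta_i$ is $\mathsf T(F)$-invariant.

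For $i=1,2$, let $\Psi_i$ be a Schwartz function supported on $F_p^\times$ at $p$. For a continuous character $\psi$ of $[\mathsf T]$ put
\[
I_i(\psi)=\int_{[\mathsf T]}\psi(z)\,\vartheta_i\bigl(\omega_i(z)(\psi_p\Psi_i)\bigr)\,dz .
\]
Here $\psi_p$ is the character of $F_p^\times$ that makes the integrand locally constant. By Lemma~\ref{bounded}, $I_i$ is a bounded measure in $\psi$.

\emph{Step 4: separating the variables.} Choose a character $\mu$ of finite order with $\int_{[\mathsf T]}\phi\mu^{-1}\ne0$. Let $\Gamma\cong\Z_p^2$ be the maximal torsion-free pro-$p$ quotient of $[\mathsf T]$. Write $\mu\xi_0=\psi^0\xi'$, with $\psi^0$ of finite order and $\xi'$ a character of $\Gamma$.

The classical theta lift of $\chi_0\psi^0$ from $\mathsf T$ to the anisotropic group $\mathrm U(W_0)$ is non-zero. Indeed, by the Siegel--Weil formula \cite{Ic} and the Rallis inner product formula, its norm is a non-zero multiple of a product of local integrals and of the value at $s=1$ of a unitary Hecke $L$-function of $L$. That character has non-trivial infinity type, so the value is finite and non-zero. At infinity the local integrals are non-zero for the Gaussian. At an inert place $W_0$ is hyperbolic, so every character occurs. At a split place, including those above $p$, the integral is positive for an eigenfunction supported on pairs of units. By weak approximation, and after translating the data away from $p$, we may assume the lift is non-zero at the identity.

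Now expand the product $\vartheta_1\vartheta_2$ in characters of $[\mathsf T]$. We obtain $\Psi_1,\Psi_2$ and finite order characters with
\[
\psi_1^0\psi_2^0=\psi^0,\qquad I_1(\psi_1^0)I_2(\psi_2^0)\ne0 .
\]
So $I_1(\psi_1^0\alpha)$ and $I_2(\psi_2^0\xi'\alpha^{-1})$ are non-zero analytic functions of a character $\alpha$ of $\Gamma$. Choose $\alpha$ at which neither vanishes. This gives $\psi_1,\psi_2$ with $\psi_1\psi_2=\mu\xi_0$ and $I_1(\psi_1)I_2(\psi_2)\ne0$.

Write the finite sum $I_i(\psi_i)$ as $\vartheta_i(\Psi_i')$, using representatives that are trivial at $p$. Then $\vartheta_i(\omega_i(z)\Psi'_i)=\psi_i(z)^{-1}I_i(\psi_i)$.

Finally, choose $\Psi_0$ with $\vartheta_0(\Psi_0)\neq0$, supported at $p$ so close to $(1,0)$ that $\det(x_1,x_2)$ is invertible on the support of $\Psi=\Psi_0\otimes\Psi'_1\otimes\Psi_2'$. This is possible. The $\Psi_{0,p}$ for which $\vartheta_0(\Psi_{0,p}\otimes\cdot)=0$ form a proper subspace stable under the rational Heisenberg group, and by irreducibility this subspace is zero. For this $\Psi$, the integral \eqref{coefficient} equals
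\[
\vartheta_0(\Psi_0)\,I_1(\psi_1)\,I_2(\psi_2)\int_{[\mathsf T]}\phi\mu^{-1}\ne0 .\qedhere
\]
\end{proof}

\subsection{The auxiliary level}
Fix $(\phi,\Phi)$ as in Proposition~\ref{nonvanishing}. For large $n$ both are spherical at $q=q_n$. For a character $\xi$ of $\cG\times\Delta_n$, let $\Theta_n(\xi)$ be given by \eqref{lift}, with the following function at each $u\mid q$ in the model \eqref{linear}:
\[
\xi_u(\det(x_1,x_2))\,\mathbf 1_{\GL_2(\cO_u)}(x_1,x_2)\,\mathbf 1(x_3,x_4).
\]
The integrand is still invariant under $\GL_2(\cO_u)$. So the $\Theta_n$ are uniformly bounded $\cV$-valued measures.

For $u\mid q$, now let $\cK_u$ be the group of $g\equiv\left(\begin{smallmatrix}g_1&*\\0&g_2\end{smallmatrix}\right)\pmod q$, with blocks of size $2$, such that $\det g_1$ is a $p^n$-th power modulo $q$. It fixes $\Theta_n$. Let $T_u$ be $q^{-1}$ times the double coset operator of $\diag(1,1,1,q^{-1})$ for $\cK_u$.

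\begin{lemma}\label{eigen}
\begin{enumerate}[(i)]
\item At a split place where all the data are spherical, $\Theta_n(\xi)$ has the Satake parameter of $\pi_L\otimes(\chi_0\xi)^{\pm1}\boxplus|\cdot|^{1/2}\boxplus|\cdot|^{-1/2}$. The sign does not depend on the place.
\item We have $U_u\Theta_n=\Theta_n$ for $u\mid p$, and $T_u\Theta_n=(1+q)\Theta_n$ for $u\mid q$.
\item The norm $\|\Theta_n(\xi_0)\|$ is bounded below by a positive constant.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is the unramified theta correspondence for $\GL_2\times\GL_4$.

(ii) At $u\mid p$, the smooth action of $\diag(1,1,1,p^{-1})$ sends $\Phi(x,y)$ to $p^{-1}\Phi(x,py)$. The factor $p^{-1}$ is cancelled by $p^k$, as $k=1$. Averaging over $\cN_u(\Z_p)$ multiplies by the indicator function of the set where the $\langle x_i,y\rangle$ are integral. On our support this set is the lattice of integral $y$, so we recover $\Phi$.

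At $u\mid q$, the cosets are indexed by the lines of $\mathbf F_q^4$ outside the first coordinate plane. Each contributes $q$ times the restriction of $\Phi$ to those $x$ that kill the line modulo $q$. Each $x$ in the support kills $q+1$ such lines.

(iii) At $u\mid q$, sum over $\GL_4(\cO_u)$ modulo the parahoric subgroup of type $(2,2)$. This does not increase the norm. It turns the Schwartz function for $\xi_0$ into $q^4$ times the indicator function of the integral matrices of rank $2$ modulo $q$. By inclusion and exclusion over sublattices of $\cO_u^2$, the lift of that function is $1-a_qq^{-2}+q^{-3}$ times the spherical lift. This factor tends to $\det(1-\gamma\mid V)\ne0$, and the spherical lift is non-zero by Proposition~\ref{nonvanishing}.
\end{proof}

\subsection{Constant terms}
\begin{proposition}\label{constant}
For each $n$, let $C_n$ be the constant term of $\Theta_n$ at a cusp of $\mathrm{Ig}$. Then the limit series of $C_n$ is divisible by $\cL(t)$.
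\end{proposition}
\begin{proof}
We use the Iwasawa decomposition for the stabilizer of $Le$, and the finiteness of class numbers for its Levi subgroup $\mathrm U(W_0)\times L^\times$. They show that the cusps of $\mathrm{Ig}$ are represented by elements $g=mg'$ of the following form. The element $m$ lies in a fixed finite subset of the adelic Levi subgroup, and is trivial at $p$ and $q$. The element $g'$ is integral everywhere, and $g'_p\in P$. Up to a constant from a fixed finite set,
\begin{equation}\label{ct}
C_n(\xi)=\int\phi(h)\,\chi_0\xi(h)\,\vartheta(\omega_0(h)\Psi)\,dh,\qquad\Psi=(\omega(g)\Phi_\xi)(0,\cdot).
\end{equation}
Take $\xi$ of finite order and non-trivial on $\Delta_n$. We first determine $\Psi$, writing $x=(x_1,x_2)$. Away from $pq$ it lies in a fixed finite set.

At $u\mid p$, let $m_0$ be the upper left $2\times2$ block of $g_u$. Then $\Psi_u$ is zero unless $m_0\in\GL_2(\Z_p)$. In that case it equals $\xi_u(\det xm_0)\mathbf 1_{\cK'_u}(xm_0)$.

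At $u\mid q$, we have $\Psi_u(x)=\int\Phi_{\xi,u}((x,0,x_4)g_u)\,dx_4$. The determinant of the first two columns of $(x,0,x_4)g_u$ has the form $\alpha\det x+\det(x\beta,x_4)$, with $\alpha\in\cO_u$ and $\beta\in\cO_u^2$. Suppose $\beta\not\equiv0\pmod q$. If $x\beta\not\equiv0$, the determinant is equidistributed as $x_4$ varies. If $x\beta\equiv0$, it is not a unit. Since $\xi_u$ is ramified, $\Psi_u=0$ in both cases. If $\beta\equiv0$, then $\Psi_u$ is zero or equals $\xi_u(\alpha\det x)\mathbf 1_{\GL_2(\cO_u)}(x)$.

Next we use a seesaw. There is an isomorphism $B\otimes_LW_0\cong B\otimes_FL$, since both sides are simple modules over $B\otimes B^{\mathrm{op}}\otimes L$. Under it, the symplectic form is the product of the norm form on $B$ and an alternating form on $L$, and $(g,z)\in\sH$ acts by $g\otimes z$. So $\omega_0$ is the restriction of the Weil representation of the similitude pair $(\mathrm{GO}(B),\GL_F(L))$. A priori the two may differ by an automorphic character of $\sH$. That character is trivial, because both actions are the unitarily normalized linear action at every split place.

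Integrate \eqref{ct} first over the norm one group $B^1$. We get a fixed multiple of
\[
\int_{L^\times\A_F^\times\backslash\A_L^\times}\mathbf g(z)\,\chi_0\xi(z)\,dz ,
\]
where $\mathbf g\in\pi_F$ is the Shimizu lift of $\phi$ and $\Psi$ \cite{Sh}. It is holomorphic of weight $2$. Its Whittaker function is the integral over $B^1(\A_F)$ of translates of $\phi$ against $\Psi$. In particular, at $u\mid pq$ its Kirillov function at $\alpha$ is obtained by integrating $\Psi_u(x)\pi_u^B(x^{-1})\phi$ over $\det x=\alpha$.

For the functions $\Psi_u$ found above, $\pi_u^B(x^{-1})\phi$ is constant on the support. At $q$ the Kirillov function is thus the one of \S\ref{defperiod}, times a value of $\xi$. At $p$ it is the restriction of that function to a coset of a fixed open subgroup of the units, times a value of $\xi$ and a fixed constant. This restriction multiplies the toric period by a fixed volume. The remaining component of $\mathbf g$ lies in a fixed finite set.

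Along the ultrafilter all these finite choices are constant, so Proposition~\ref{basechange} applies.
\end{proof}

\section{Congruences and Selmer classes}\label{sec:cong}

In this section we assume that $t^b\mid\cL(t)$. Let $\Theta_n^b\in\cV[t]/(t^b)$ be obtained from $\Theta_n$ by integrating against $\xi_0$ on $\cG$ and $(1+t)^j$ on $\Delta_n$. It is well defined modulo a power of $p$ that tends to infinity.

\subsection{Galois representations}\label{galois}
Let $\Pi$ be a cuspidal representation of $\sG$ generated by a holomorphic form, of weight as in Lemma~\ref{lifting} and level $\cK=\cK_p(m)\prod_{u\nmid p}\cK_u$. Let $x$ be a system of eigenvalues on $\Pi^\cK$ of the spherical operators at split places, the $U_u$ and the $T_u$. Assume that the $x(U_u)$ are $p$-adic units.

Since the weight is regular, $\Pi$ has a base change to $\GL_4/L$, compatible at the split places and at the unramified places \cite[Corollaire~5.3]{Lab}. It is an isobaric sum of conjugate self-dual cuspidal representations. By \cite{CH,Ca1,Ca2} we obtain a semisimple representation $\rho_x\colon G_L\to\GL_4(\bar\Q_p)$. We normalize it so that $\rho_x^c\cong\rho_x^\vee(1)$. It is unramified outside $Npq$, pure of weight $-1$, and de Rham, and it satisfies local-global compatibility at all split places. There is a prime $v_0\in\{v,\bar v\}$, independent of $x$, above which its Hodge--Tate weights are
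\[
k-1,\quad 2-k_3,\quad 1-k_2,\quad -k_1 .
\]
We record four consequences.

\begin{enumerate}[(G1)]
\item \emph{A character $\psi\subset\rho_x$ satisfies $\psi\psi^c=\eps$.} The character $\eps(\psi^c)^{-1}$ also occurs in $\rho_x$. By purity it has the same Hodge--Tate weights as $\psi$, and the weights of $\rho_x$ are distinct.

\item \emph{For $w\mid v_0$ above $u$, the representation $\rho_x|_{G_w}$ contains a character $\psi_w$. It is $\eps^{k-1}$ times the unramified character with Frobenius value $x(U_u)^{\pm1}$.} Indeed, $p^{3/2-k}x(U_u)$ is the value at $p^{-1}$ of an unramified character of $\GL_1$ in the normalized Jacquet module of $\Pi_u$. It gives a Frobenius eigenvalue on $D_{\mathrm{pst}}$ whose slope is the extreme one, corresponding to the weight $k-1$. By weak admissibility this slope is simple and gives a subrepresentation. Simplicity also shows that $U_u$ is semisimple on the part of $\Pi^\cK$ where its eigenvalues are units.

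\item \emph{For $w\mid u\mid N$ with $u\nmid p$, the conductor exponent of $\rho_x|_{G_w}$ is at most $c_u$.} This holds by \cite{JPSS}, as $\Pi_u$ is generic.

\item \emph{For one of the two places $w$ above each $u\mid q$, the eigenvalues of a Frobenius element can be numbered $r_1,\dots,r_4$ so that $x(T_u)=r_1+r_2$ and the following holds. If $r_i\notin\{r_j,qr_j,q^{-1}r_j\}$ for all $i\le2<j$, then the generalized eigenspaces of $r_1,r_2$ form an unramified direct summand of $\rho_x|_{G_w}$.} Indeed, $\Pi_u^{\cK_u}$ is isomorphic to the invariants in the Jacquet module for $\GL_2\times\GL_2$. The second factor is spherical, and $T_u$ is its standard Hecke operator. Under the stated condition, a monodromy operator involving $r_1$ or $r_2$ would make that factor a Steinberg representation. The same description shows that $T_u$ is annihilated by $D_u(X)=\prod_{i<j}(X-r_i-r_j)$.
\end{enumerate}

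\subsection{The Hecke algebra}
\begin{lemma}\label{Hecke}
There are reduced local finite flat $\cO$-algebras $\TT_n$, whose $\bar\Q_p$-points are systems $x$ as in \S\ref{galois}, and homomorphisms
\[
\lambda_n\colon\TT_n\to\cO[t]/(t^b,p^{s_n}),\qquad s_n\to\infty,
\]
with the following properties. The algebra $\TT_n$ contains the coefficients of the characteristic polynomials of $\rho_n=(\rho_x)_x$. In the limit, $\lambda_n$ sends $\tr\rho_n$ to the trace of $(V\otimes R_b(\nu^{\pm1}))\oplus1\oplus\eps$. It sends each $\psi_w$ to $1$ and each $T_u$ to $2$.
\end{lemma}
\begin{proof}
Approximate $\xi_0$ at $p$ by a locally constant function. Modulo any given power of $p$, the coefficients of $\Theta_n^b$ then lie in $M_1$ and have level $\cK$ for some $m$. By Proposition~\ref{constant}, their constant terms tend to $0$, uniformly over the cusps.

Apply Lemma~\ref{lifting} at a neat normal subgroup of fixed index, and take the trace back to $\cK$. A fixed multiple of $\Theta_n^b$ is then congruent, modulo a power of $p$ tending to infinity, to coordinates of cusp forms of level $\cK$.

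Consider the $\cO$-algebra generated by our Hecke operators on this space of cusp forms. It preserves a lattice, so it is finite and flat. Suppose a polynomial in the operators kills the space. Then its eigenvalue on $\Theta_n^b$ kills $\Theta_n^b$ to that precision. By Lemma~\ref{eigen}(iii), the eigenvalue vanishes after a bounded loss of precision. This defines $\lambda_n$, and we pass to the local factor through which it factors. In that factor the $U_u$ are units. The stated limits follow from Lemma~\ref{eigen}, the Chebotarev density theorem, and the congruence for $k$.

It remains to remove nilpotents. Only the $T_u$ can fail to be semisimple. By (G4), the element $\prod_{u\mid q}D_u'(T_u)$ kills the nilradical. Modulo $t$, the limiting Frobenius eigenvalues at $q$ are $1,1,\alpha,\alpha^{-1}$, where $\alpha\ne1$ is an eigenvalue of $\gamma$. So $2$ is a simple root of the limit of $D_u$, and $\lambda_n(D_u'(T_u))$ tends to a unit of $R_b$. After another bounded loss of precision, $\lambda_n$ kills the nilradical.
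\end{proof}

Let $\mathsf R_n\subset\prod_xM_4(\bar\Q_p)$ be the $\TT_n$-algebra generated by the image of $\rho_n$. On a fixed open subgroup this image is pro-$p$. It has a bounded number of topological generators, since only one rational prime of ramification varies. The algebra $\mathsf R_n$ satisfies the identities of $4\times4$ matrices, and each group element is integral of degree $4$ over $\TT_n$. By Shirshov's theorem \cite[\S4.2]{Ro}, $\mathsf R_n$ is spanned over $\TT_n$ by a bounded number of group elements.

The $\lambda_n$ define $\lambda\colon(\prod^*\TT_n)[1/p]\to R_b$. It is surjective, as one sees from traces of inertia at $q$. Let $\bT$ be the Henselization of the source at the corresponding maximal ideal, and put
\[
\bR=\Bigl(\textstyle\prod^*\mathsf R_n\Bigr)\otimes_{\prod^*\TT_n}\bT .
\]
This is a finite $\bT$-algebra spanned by $\bG_L$, and $\lambda$ extends to $\bT$. Every $\bT$-linear map $\bR\to R_b$ restricts to an admissible function on $\bG_L$. Indeed, the coefficients of $\rho_n(\sigma)$ in the spanning set can be chosen continuously in $\sigma$.

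Identities in $\bR$ can be tested pointwise, as follows. Put $\mathbf F=\prod^*\prod_x\bar\Q_p$. This ring is absolutely flat, and its residue fields are ultraproducts of $\bar\Q_p$ over pairs $(n,x)$. By flatness, $\bR$ embeds in $M_4(\bT\otimes\mathbf F)$. The ring $\bT\otimes\mathbf F$ is ind-\'etale over $\mathbf F$. So it is reduced and has the same residue fields. Call its prime ideals \emph{points}. Then:
\begin{itemize}
\item an element of $\bT$ or $\bR$ that vanishes at all points is zero;
\item a unit of $\bT$ vanishes at no point;
\item by \L o\'s's theorem, a statement of linear algebra about boundedly many elements, valid for all $\rho_x$, holds at every point.
\end{itemize}
For example, $\bR$ acts semisimply at every point.

\subsection{The lower bound}
\begin{theorem}\label{lower}
If $t^b\mid\cL(t)$, then $\dim_\kk\Sel_{v_0}(L,V\otimes R_b(\nu^{\pm1}))\ge b$ for one of the signs.
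\end{theorem}
\begin{proof}
The trace makes $\bR$ a Cayley--Hamilton algebra over the Henselian ring $\bT$. Its residual representation $V\oplus1\oplus\eps$ is multiplicity free. By \cite[Theorem~1.4.4]{BC}, $\bR$ is a generalized matrix algebra. Write $e_V,e_1,e_\eps$ for its idempotents and $\cA_{i,j}$ for its off-diagonal modules, which are finitely generated. For $\{i,j,l\}=\{V,1,\eps\}$ put $\bar\cA_{i,j}=\cA_{i,j}/\cA_{i,l}\cA_{l,j}$.

We use \cite[Proposition~1.5.1 and Theorem~1.5.5]{BC}. The ideals $\cA_{i,j}\cA_{j,i}$ lie in $\ker\lambda$. Moreover, $\Hom_\bT(\bar\cA_{i,j},R_b)$ injects into the group of extensions of the $j$-th summand by the $i$-th summand over $R_b$. The same holds over $\kk$. Each such extension receives a map from $\bR e_j$ that is onto its quotient, and its cocycle is admissible.

\emph{Step 1: the conditions at $p$.} Let $w\mid v_0$. Choose in each $\rho_x$ a non-zero vector on which $G_w$ acts by $\psi_w$. Together these give a vector $\mathbf u_w$ over $\bT\otimes\mathbf F$ that is non-zero at every point.

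Every simple quotient of $\bR\mathbf u_w$ has a non-zero $G_w$-fixed vector. Since $\H^0(L_w,V)=0$, every such quotient is the trivial representation. By Nakayama's lemma, the map $\bR e_1\to\bR\mathbf u_w$ is surjective. It is also injective. Indeed, at each point $e_1$ has rank one and $\bR$ acts semisimply, so $\bR e_1$ spans a simple module there.

Thus $\bR e_1$ has a generator on which $G_w$ acts by $\psi_w$. As $\lambda(\psi_w)=1$, all the extensions above with $j=1$ split at $w$. At the places above the conjugate of $v_0$, the representation $\rho_x$ has the quotient $\eps(\psi_w^c)^{-1}$. The same argument for the right module $e_\eps\bR$ shows that all the extensions with $i=\eps$ split at those places.

\emph{Step 2: $\bar\cA_{\eps,1}=0$.} Otherwise there is a non-split extension $\mathscr E$ of $\kk$ by $\kk(1)$. By Step~1 it splits at all places above $p$. We claim that it is unramified at all other places.

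Let $w\mid q$ be as in (G4). Over $\bT$, the characteristic polynomial of Frobenius factors into two quadratics, reducing to $(X-1)^2$ and $(X-\alpha)(X-\alpha^{-1})$. Let $\mathsf e\in\bR$ be the idempotent of the first factor. Since $T_u$ reduces to $2$ and $q$ reduces to $1$, at every point $r_1,r_2$ are the roots of the first factor, and the condition in (G4) holds. So $(\sigma-1)\mathsf e=0$ for all $\sigma$ in inertia. As $\mathsf e$ acts as the identity on $\mathscr E$, inertia acts trivially on $\mathscr E$. The conjugate place is handled by $\rho_x^c\cong\rho_x^\vee(1)$.

Let $w\mid N$ with $w\nmid p$. By (G3), only finitely many inertial types occur among the $\rho_x$. They are distinguished by traces, and $\bT$ is local. So at every point the type is that of $V\oplus1\oplus\eps$.

There is an element $\mathsf n\in\kk[I_w]$ that acts on all our representations as the monodromy operator on the unipotent part of inertia, and as zero on the rest. For a fixed type, the conductor exponent is a constant plus the rank of $\mathsf n$. So (G3) shows that at every point the rank of $\mathsf n$ is at most its rank on $V$, which is $0$ or $1$.

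If that rank is $0$, then $\mathsf n=0$ in $\bR$. If it is $1$, choose $\mathsf r\in e_V\bR e_V$ such that $\tr(\mathsf n\mathsf r)$ is a unit. The identity $\mathsf n\mathsf r\mathsf n=\tr(\mathsf n\mathsf r)\mathsf n$ holds at every point, so $\mathsf n\in\bR e_V\bR$. In both cases $\mathsf n$ kills $\mathscr E$. This proves the claim.

The class of $\mathscr E$ therefore comes from $\H^1(G_{L,S},\kk(1))$, and by Kummer theory it lies in $\cO_L^\times\otimes\kk$. This space is a line, spanned by the fundamental unit of $F$. That unit has non-zero $p$-adic logarithm, which contradicts the splitting at $p$.

\emph{Step 3: $\cA_{V,1}$ is a faithful $\bT$-module.} Choose $\sigma\in G_L$ with $\eps(\sigma)\neq1$ and $\tr(\sigma c\mid V)\ne0$. Then $\eps(\sigma)$ is not an eigenvalue of $(\sigma c)^2$ on $V\oplus1\oplus\eps$. So
\[
d=\det\bigl(\eps(\sigma)-\rho_n((\sigma c)^2)\bigr)
\]
is a unit of $\bT$.

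Suppose that $\cA_{V,1}$ vanishes at some point. By Step~2, $\cA_{\eps,1}$ vanishes there too. Then $\bR e_1$ spans a line at that point, so $\mathbf u_w$ spans a stable line. By (G1), $d$ vanishes there, which is impossible. Hence an element of $\bT$ that kills $\cA_{V,1}$ vanishes at every point, and is zero.

\emph{Step 4: conclusion.} By Step~2,
\[
\cA_{V,\eps}\cA_{\eps,1}=\cA_{V,\eps}\cA_{\eps,V}\cA_{V,1}\subset(\ker\lambda)\cA_{V,1}.
\]
So $\bar\cA_{V,1}\otimes R_b=\cA_{V,1}\otimes R_b$. By Step~3 the Fitting ideal of this $R_b$-module is zero, so its dimension is at least $b$. Its $R_b$-dual has the same dimension. By Step~1 this dual injects into $\Sel_{v_0}(L,V\otimes R_b(\nu^{\pm1}))$.
\end{proof}

\section{The $p$-converse theorems}\label{sec:proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{thmA}]
Choose $K$ and $K'$ as in \S\ref{choice}, and $\gamma$ as in Proposition~\ref{upper}. If $y_K$ were torsion, then $t^b\mid\cL(t)$ by Proposition~\ref{vanishing}. Theorem~\ref{lower} would then contradict Proposition~\ref{upper}.

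So $y_K$ has infinite order. By the Gross--Zagier formula, $L(f,s)L(f\otimes\eta_K,s)$ has a simple zero at $s=1$. The second factor vanishes to order $1-r$, so the first vanishes to order $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By \cite{Ri,KW}, $A$ is isogenous to a power of $A_f$ for a newform $f$ of weight $2$ with totally real Hecke field, hence with trivial character. We may assume $A=A_f$. Then
\[
\corank_{\Z_p}\Sel_{p^\infty}(A/\Q)=\sum_{\fp\mid p}[\Q_{f,\fp}:\Q_p]\,\dim\H^1_f(\Q,V_\fp(f)),
\]
and the local degrees add up to $\dim A$. So one of the dimensions on the right is some $r\le1$. By Theorem~\ref{thmA}, $f$ has analytic rank $r$. So do its Galois conjugates \cite[V.1]{GZ}, and \eqref{GZK} gives the result.
\end{proof}

\subsection{Applications to elliptic curves over number fields}
\begin{corollary}
Let $p$ be any prime, and let $E$ be an elliptic curve over a number field $M$. Put $s=\corank_{\Z_p}\Sel_{p^\infty}(E/M)$. Suppose that the Weil restriction of $E$ to $\Q$ has real multiplication, and that $s<2[M:\Q]$. Then
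\[
\ord_{z=1}L(E/M,z)=\rk_\Z E(M)=s
\]
and $\#\Sha(E/M)<\infty$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thmB} to the Weil restriction.
\end{proof}

For $M=\Q$ this is the $p$-converse for all elliptic curves and all primes, and it contains the main theorem of \cite{KY}. For $\Q$-curves of this kind over quadratic fields, it applies in Selmer corank up to $3$.

\begin{thebibliography}{CGLS}

\bibitem[BC]{BC} J.~Bella\"iche and G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque \textbf{324} (2009).

\bibitem[Be]{Be} J.~Bernstein, \emph{$P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$ (non-Archimedean case)}, Lecture Notes in Math. \textbf{1041} (1984), 50--102.

\bibitem[BDP]{BDP} M.~Bertolini, H.~Darmon and K.~Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. \textbf{162} (2013), 1033--1148.

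\bibitem[Bo]{Bo} F.~Bogomolov, \emph{Sur l'alg\'ebricit\'e des repr\'esentations $\ell$-adiques}, C. R. Acad. Sci. Paris \textbf{290} (1980), 701--703.

\bibitem[BSW]{BSW} A.~Burungale, C.~Skinner and X.~Wan, \emph{A refined non-vanishing of the $p$-adic logarithm of a rational point on an abelian variety}, arXiv:2603.20886.

\bibitem[BT]{BT} A.~Burungale and Y.~Tian, \emph{Notes on the $p$-converse to the Gross--Zagier and Kolyvagin theorem for odd $p$, as announced by OpenAI}, arXiv:2612.09147.

\bibitem[BT2]{BT2} A.~Burungale and Y.~Tian, \emph{A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem for elliptic curves with abelian two-division field}, arXiv:2611.11566.

\bibitem[Ca1]{Ca1} A.~Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. \textbf{161} (2012), 2311--2413.

\bibitem[Ca2]{Ca2} A.~Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory \textbf{8} (2014), 1597--1646.

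\bibitem[CGLS]{CGLS} F.~Castella, G.~Grossi, J.~Lee and C.~Skinner, \emph{On the anticyclotomic Iwasawa theory of rational elliptic curves at Eisenstein primes}, Invent. Math. \textbf{227} (2022), 517--580.

\bibitem[CH]{CH} G.~Chenevier and M.~Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. \textbf{1} (2013), 53--73.

\bibitem[CV]{CV} C.~Cornut and V.~Vatsal, \emph{Nontriviality of Rankin--Selberg $L$-functions and CM points}, in $L$-functions and Galois representations, LMS Lecture Note Ser. \textbf{320} (2007), 121--186.

\bibitem[FC]{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Fl]{Fl} M.~Flach, \emph{A generalisation of the Cassels--Tate pairing}, J. Reine Angew. Math. \textbf{412} (1990), 113--127.

\bibitem[FH]{FH} S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$}, Ann. of Math. \textbf{142} (1995), 385--423.

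\bibitem[FP]{FP} C.~Fuchs and D.~H.~Pham, \emph{The $p$-adic analytic subgroup theorem revisited}, $p$-Adic Numbers Ultrametric Anal. Appl. \textbf{7} (2015), 143--156.

\bibitem[Gr]{Gr} B.~Gross, \emph{Kolyvagin's work on modular elliptic curves}, in $L$-functions and arithmetic, LMS Lecture Note Ser. \textbf{153} (1991), 235--256.

\bibitem[GP]{GP} B.~Gross and D.~Prasad, \emph{Test vectors for linear forms}, Math. Ann. \textbf{291} (1991), 343--355.

\bibitem[GZ]{GZ} B.~Gross and D.~Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. \textbf{84} (1986), 225--320.

\bibitem[Ha]{Ha} M.~Harris, \emph{$L$-functions of $2\times2$ unitary groups and factorization of periods of Hilbert modular forms}, J. Amer. Math. Soc. \textbf{6} (1993), 637--719.

\bibitem[Hi]{Hi} H.~Hida, \emph{$p$-adic automorphic forms on Shimura varieties}, Springer, 2004.

\bibitem[Ic]{Ic} A.~Ichino, \emph{On the Siegel--Weil formula for unitary groups}, Math. Z. \textbf{255} (2007), 721--729.

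\bibitem[JPSS]{JPSS} H.~Jacquet, I.~Piatetski-Shapiro and J.~Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. \textbf{256} (1981), 199--214.

\bibitem[KRZ]{KRZ} E.~Katz, J.~Rabinoff and D.~Zureick-Brown, \emph{Uniform bounds for the number of rational points on curves of small Mordell--Weil rank}, Duke Math. J. \textbf{165} (2016), 3189--3240.

\bibitem[KY]{KY} T.~Keller and M.~Yin, \emph{$p$-converse theorems for elliptic curves of potentially good ordinary reduction at Eisenstein primes}, arXiv preprint, October 2024.

\bibitem[KW]{KW} C.~Khare and J.-P.~Wintenberger, \emph{Serre's modularity conjecture (I)}, Invent. Math. \textbf{178} (2009), 485--504.

\bibitem[KMR]{KMR} Z.~Klagsbrun, B.~Mazur and K.~Rubin, \emph{Disparity in Selmer ranks of quadratic twists of elliptic curves}, Ann. of Math. \textbf{178} (2013), 287--320.

\bibitem[KL]{KL} V.~Kolyvagin and D.~Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. \textbf{1} (1990), 1229--1253.

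\bibitem[Ku]{Ku} S.~Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. \textbf{87} (1994), 361--401.

\bibitem[Lab]{Lab} J.-P.~Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, Int. Press, 2011, 429--470.

\bibitem[Lan]{Lan} K.-W.~Lan, \emph{Compactifications of PEL-type Shimura varieties and Kuga families with ordinary loci}, World Scientific, 2018.

\bibitem[Mi]{Mi} A.~M\'inguez, \emph{Correspondance de Howe explicite: paires duales de type II}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008), 717--741.

\bibitem[MVW]{MVW} C.~M\oe glin, M.-F.~Vign\'eras and J.-L.~Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. \textbf{1291}, Springer, 1987.

\bibitem[Ne07]{Ne07} J.~Nekov\'a\v r, \emph{The Euler system method for CM points on Shimura curves}, in $L$-functions and Galois representations, LMS Lecture Note Ser. \textbf{320} (2007), 471--547.

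\bibitem[Ne13]{Ne13} J.~Nekov\'a\v r, \emph{Some consequences of a formula of Mazur and Rubin for arithmetic local constants}, Algebra Number Theory \textbf{7} (2013), 1101--1120.

\bibitem[OA1]{OA1} OpenAI, \emph{The Selmer converse for elliptic curves at every prime}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem[OA2]{OA2} OpenAI, \emph{Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem[Ri]{Ri} K.~Ribet, \emph{Abelian varieties over $\Q$ and modular forms}, in Modular curves and abelian varieties, Progr. Math. \textbf{224} (2004), 241--261.

\bibitem[Ro]{Ro} L.~Rowen, \emph{Polynomial identities in ring theory}, Academic Press, 1980.

\bibitem[Sh]{Sh} H.~Shimizu, \emph{Theta series and automorphic forms on $\GL_2$}, J. Math. Soc. Japan \textbf{24} (1972), 638--683.

\bibitem[Sk]{Sk} C.~Skinner, \emph{A converse to a theorem of Gross, Zagier, and Kolyvagin}, Ann. of Math. \textbf{191} (2020), 329--354.

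\bibitem[SU]{SU} C.~Skinner and E.~Urban, \emph{The Iwasawa main conjectures for $\GL_2$}, Invent. Math. \textbf{195} (2014), 1--277.

\bibitem[Sw]{Sw} N.~Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.

\bibitem[Wa]{Wa} J.-L.~Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. \textbf{54} (1985), 173--242.

\bibitem[Wan]{Wan} X.~Wan, \emph{Iwasawa main conjecture for Rankin--Selberg $p$-adic $L$-functions}, Algebra Number Theory \textbf{14} (2020), 383--483.

\bibitem[Zh]{Zh} W.~Zhang, \emph{Selmer groups and the indivisibility of Heegner points}, Camb. J. Math. \textbf{2} (2014), 191--253.

\end{thebibliography}

\end{document}
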